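# Stable Type II Blow-up for the Drift-Diffusion Equation with Fractional Dissipation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the asymptotic behavior of blow-up solutions to the drift-diffusion equation with dissipation $(-\Delta)^{\theta/2}$. We treat the plane with $1<\theta<2$, and the line with $1/2\le\theta<1$, where the problem is the supercritical fractal Burgers equation. For an open set of radial data, the solution concentrates a stationary solution and blows up faster than the self-similar rate. The rate is $(T-t)^{-\theta/(s-\theta)}$, where $s$ solves an explicit equation in gamma functions. The singularity at the blow-up time is universal, including its coefficient.

## 1. Introduction

This paper concerns singularities in the Cauchy problem

$$
\partial_tu+(-\Delta)^{\theta/2}u+\nabla\cdot(u\nabla\psi)=0,\qquad -\Delta\psi=u,\qquad u(0,x)=u_0(x),\quad x\in\mathbb R^n, \tag{1.1}
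$$

where $0<\theta<\min\{n,2\}$. After the change $u\mapsto-u$, this is the drift-diffusion model treated by Yamamoto and Sugiyama [19]. With the present sign, its nonnegative solutions are those of the Keller–Segel system with fractional diffusion. When $n=1$, the field $\omega=\partial_x\psi$ solves the fractal Burgers equation

$$
\partial_t\omega+(-\partial_x^2)^{\theta/2}\omega+\omega\,\partial_x\omega=0, \tag{1.2}
$$

whose critical case $\theta=1$ is also discussed in [19].

The expansions in [19] describe solutions which are assumed to be global and to decay like the linear flow. This assumption can fail. Blow-up was proved in [3, 14, 18] for (1.1), and in [1, 8, 13] for (1.2). Those proofs do not identify the rate or the shape of the singularity, and our aim is to find both.

If $u$ blows up at time $T$, the maximum principle gives $\|u(t)\|_\infty\ge(T-t)^{-1}$. The blow-up is of *type I* if $(T-t)\|u(t)\|_\infty$ stays bounded, and of *type II* otherwise. For $n=\theta=2$, type II blow-up was constructed by Herrero and Velázquez [12], and its stability was proved in [6, 17].

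For (1.2), Chickering, Moreno-Vasquez and Pandya [5] and Oh and Pasqualotto [15] constructed type I singularities for which the dissipation is a perturbation of the inviscid flow. These are stable when $\theta<2/3$. For $2/3\le\theta<1$, the construction in [15] uses unstable inviscid profiles. To our knowledge, no stable singularity has been described in that range, nor for the planar problem with $1<\theta<2$.

From now on, unless stated otherwise, we assume

$$
n=2,\quad 1<\theta<2,\qquad\text{or}\qquad n=1,\quad \tfrac12\le\theta<1. \tag{1.3}
$$

Define

$$
\ell_d(\sigma)=2^\theta\frac{\Gamma(\frac{\sigma+\theta}2)\Gamma(\frac{d-\sigma}2)}{\Gamma(\frac\sigma2)\Gamma(\frac{d-\sigma-\theta}2)},\qquad q(\sigma)=\frac{\ell_{n+2}(\sigma)}{2n-\theta-\sigma},\qquad u_*(x)=\ell_{n+2}(\theta)|x|^{-\theta}.
$$

The function $u_*$ is a singular stationary solution away from the origin (cf. [4]). Let $s$ be the smallest positive root of

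$$
q(s)=2q(\theta). \tag{1.4}
$$

Under (1.3) we have $\theta<s<2\theta$ (see Proposition 3.5). We work in the space $\mathcal X$ of smooth radial functions for which all the norms

$$
\|u\|_{(k)}=\max_{|\alpha|\le k}\ \sup_x\,(1+|x|^2)^{(\theta+|\alpha|)/2}|\partial^\alpha u(x)|
$$

are finite. The first result provides the blow-up profile.

**Theorem 1.1.** *Equation (1.1) has a positive, radially nonincreasing stationary solution $U\in\mathcal X$ such that $U(x)=u_*(x)+O(|x|^{-s})$ as $|x|\to\infty$.*

Our main result in the plane is the following.

**Theorem 1.2.** *Let $n=2$ and $1<\theta<2$. There is a set $\mathcal O\subset\mathcal X$, open with respect to $\|\cdot\|_{(6)}$ and containing nonnegative compactly supported functions of every positive mass, with the following property. For $u_0\in\mathcal O$, the solution blows up at a finite time $T$. There are constants $\lambda,\gamma>0$ and a function*

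$$
L(t)=\lambda(T-t)^{\frac1{s-\theta}}\bigl(1+O((T-t)^\gamma)\bigr) \tag{1.5}
$$

*such that, for every $0<\varepsilon<2\theta-s$,*

$$
\Bigl|u(t,x)-L(t)^{-\theta}U\Bigl(\frac x{L(t)}\Bigr)\Bigr|\le C_\varepsilon\,(|x|+L(t))^{\theta-s-\varepsilon} \tag{1.6}
$$

*on $[0,T)\times\mathbb R^n$. In particular,*

$$
\lim_{t\to T}(T-t)^{\frac\theta{s-\theta}}\|u(t)\|_\infty\in(0,\infty),\qquad \lim_{x\to0}\frac{u(T,x)}{u_*(x)}=1. \tag{1.7}
$$

Since $s<2\theta$, the exponent $\theta/(s-\theta)$ exceeds $1$, so the blow-up is of type II. For example, $\theta=3/2$ gives $s\approx2.65$ and an exponent of about $1.3$.

The restriction $\theta>1$ is intrinsic to this mechanism. In the plane, $s<2\theta$ holds if and only if $\theta>1$. At $\theta=1$, direct substitution shows that

$$
u(t,x)=A\bigl(|x|^2+(A-1)^2(T-t)^2\bigr)^{-1/2},\qquad A>1,
$$

solves (1.1), and these solutions are of type I.

On the line, the same phenomenon occurs in the supercritical range.

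**Theorem 1.3.** *Let $n=1$ and $1/2\le\theta<1$. Then all the conclusions of Theorem 1.2 hold. Moreover, $\mathcal O$ contains data $u_0=-\partial_x\omega_0$ with odd $\omega_0\in C_c^\infty(\mathbb R)$. For $u_0\in\mathcal O\cap L^1$, the odd solution $\omega$ of (1.2) stays bounded in $C^{1-\theta}(\mathbb R)$, while*

$$
\|\partial_x\omega(t)\|_\infty\sim c\,(T-t)^{-\frac\theta{s-\theta}}\quad(t\to T),\qquad \omega(T,x)\sim-\frac{\ell_3(\theta)}{1-\theta}\,\frac{x}{|x|^{\theta}}\quad(x\to0)
$$

*for some $c>0$.*

Here $s<1$, so the exponent is larger than $\theta/(1-\theta)$ and diverges as $\theta$ approaches the critical value $1$. For $1/2\le\theta<2/3$, this regime coexists with the stable one of [5, 15].

The stability in Theorems 1.2 and 1.3 is with respect to radial perturbations, which are odd perturbations for (1.2). We do not claim that every blow-up is of this kind, and we do not treat $n\ge3$.

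The proof has two parts. An elliptic estimate shows that a solution with a small time derivative is close to a rescaled stationary solution. In turn, this closeness lets us trap the time derivative between two multiples of the scaling mode.

Matching a stationary core with a singular stationary solution goes back to Herrero and Velázquez [11]. Deriving a type II rate from bounds on the time derivative is suggested by work on viscous Hamilton–Jacobi equations [10, 16]. We also use the nonlinear maximum principle of Constantin and Vicol [7], and Mellin analysis of the kind used for fractional Hardy operators in [2].

**Notation.** We write $r=|x|$, $\langle r\rangle=(1+r^2)^{1/2}$ and $D=r\partial_r=x\cdot\nabla$. A radial function is identified with its profile, so it can be regarded as a function on any $\mathbb R^d$. The operator $(-\Delta)^{\theta/2}$ on $\mathbb R^d$ is denoted by $\Lambda_d$. We put $|\nabla^ku|=\max_{|\alpha|=k}|\partial^\alpha u|$ and, for a given scale $L>0$,

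$$\rho=(r^2+L^2)^{1/2}.$$

The relation $f\asymp g$ means $cg\le f\le Cg$, with positive constants that may change between lines. Finally, we set $\kappa=2\theta-s$ and fix $\delta>0$ such that

$$
3\delta<\min\{\kappa,\ s-\theta\},\qquad\text{and}\quad s+3\delta<1\ \text{ if } n=1.
$$

## 2. Preliminaries

We use two classical identities for radial functions (see [9]):

$$
\Lambda_dr^{-\sigma}=\ell_d(\sigma)r^{-\sigma-\theta}\quad(r>0,\ -\theta<\operatorname{Re}\sigma<d),\qquad \Lambda_d(d+D)=(d+D)\Lambda_{d+2}. \tag{2.1}
$$

The second is the divergence of Bochner's relation $\Lambda_d(xf)=x\Lambda_{d+2}f$.

On bounded functions, $(d+D)^{-1}f=\int_0^1f(\lambda r)\lambda^{d-1}d\lambda$. For $d>\theta$, this operator preserves bounds of the form $|\nabla^kf|\le C\rho^{-\theta-k}$. Splitting the singular integral at distance $\rho/2$, and integrating by parts in the far region, we also have for $0<\sigma<d$

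$$
|\nabla^kf|\le C\rho^{-\sigma-k}\ \ (k\le j+2)\quad\Longrightarrow\quad|\nabla^j\Lambda_df|\le C\rho^{-\sigma-\theta-j}. \tag{2.2}
$$

By *interpolation* we mean the Landau–Kolmogorov inequality in the variable $\log r$. It says that if $|D^if|\le M$ for $i\le k$ and $|f|\le\epsilon M$ on $[r/2,2r]$, with $\epsilon\le1$, then $|D^jf(r)|\le CM\epsilon^{1-j/k}$ for $j\le k$.

For radial $u$, we have $\nabla\psi=-xw$ with $w=(n+D)^{-1}u$. Thus (1.1) reads

$$
\partial_tu+\Lambda_nu=wDu+u^2, \tag{2.3}
$$

and (2.1) gives $\partial_tw+\Lambda_{n+2}w=(n+\frac12D)w^2$. When $n=2$, we integrate once more. Define the unknown $F$ and the associated objects as follows.

| | $F$ | $m$ | $p$ | $\mathcal B(F,G)$ | $V_F$ |
|---|---|---|---|---|---|
| $n=1$ | $w$ | $3$ | $2-\theta$ | $(1+\frac12D)(FG)$ | $(2+D)w$ |
| $n=2$ | $(4+D)^{-1}w$ | $6$ | $4$ | $\frac12(4+D)F\cdot(4+D)G$ | $4w$ |

We write $w_F$ and $u_F$ for the functions $w$ and $u$ that correspond to $F$. In both cases, (1.1) is equivalent to the following equation on $\mathbb R^m$:

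$$
\partial_tF=\mathcal N(F):=-\Lambda_mF+\mathcal B(F,F).
$$

Its linearization is

$$
\mathcal L_F\phi=-\Lambda_m\phi+2\mathcal B(F,\phi)=-\Lambda_m\phi+w_FD\phi+V_F\phi,
$$

and

$$
\mathcal N(G)-\mathcal N(F)=\mathcal L_F(G-F)+\mathcal B(G-F,G-F)=\mathcal L_{(F+G)/2}(G-F). \tag{2.4}
$$

At a global maximum of $\phi$, we have

$$
\mathcal L_F\phi\le V_F\phi,\quad\text{with strict inequality unless $\phi$ is constant.} \tag{2.5}
$$

Put $c_*=2q(\theta)$. Let $F_*=k_*r^{-\theta}$ be the function with $w_{F_*}=c_*r^{-\theta}$, so that $u_{F_*}=u_*$, and let $\mathcal L_*=\mathcal L_{F_*}$. Since $\ell_m(\sigma)=(p-\sigma)q(\sigma)$, we obtain $\mathcal N(F_*)=0$ for $r>0$ and

$$
\mathcal L_*r^{-\sigma}=P(\sigma)r^{-\sigma-\theta},\qquad P(\sigma)=c_*(p-\sigma)-\ell_m(\sigma)=(p-\sigma)(c_*-q(\sigma)). \tag{2.6}
$$

By Proposition 3.5, $P>0$ on $(0,s)$ and $P<0$ on $(s,p)$. Furthermore, $s$ is a simple zero, and it is the only zero in the strip $0<\operatorname{Re}\sigma<p$.

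The first lemma shows that a scale-invariant bound on $u$ controls all its derivatives.

**Lemma 2.1.** *Let $u$ be a smooth radial solution of (2.3) on $[0,t_1]$, whose derivatives are bounded and vanish at infinity. Let $|\dot L(t)|\le L(t)^{1-\theta}$ and $k\ge1$, and assume $|\nabla^ju|\le G_j\rho^{-\theta-j}$ for $0\le j<k$. There is $G^*=G^*(G_0,\dots,G_{k-1})$ such that, for every $G_k\ge G^*$, the bound $|\nabla^ku|\le G_k\rho^{-\theta-k}$ holds on $[0,t_1]$ if it holds at $t=0$.*

*Proof.* Let $G>G_k$, $\epsilon>0$ and $\mu=\rho^{-\theta-k}+\epsilon$. Consider the first time at which $g=\pm\partial^\alpha u$, for some $|\alpha|=k$, touches $G\mu$, say at $x_0$. We have $|\nabla^j\mu|\le C\rho^{-j}\mu$ and $|\partial_t\mu|\le C\rho^{-\theta}\mu$.

Differentiate (2.3). For $k=1$, the commutator with $wD$ is $(w+Dw)g$, where $Dw=u-nw$. For $k\ge2$, each product contains at most one derivative of order $k$. Hence, at the touching point,

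$$
\Lambda_ng\le C(G+1)\rho^{-\theta}\mu,
$$

with $C$ depending only on $G_0,\dots,G_{k-1}$.

Now split the integral defining $\Lambda_ng(x_0)$ by a smooth cut-off at distance $\eta\rho$, with $\eta<1/4$. Since $g\le G\mu$, the near part is at least $-CG\rho^{-\theta}\mu$. In the far part, integrate $k$ times by parts and use $\int_{|x|\le R}|u|\le CG_0R^{n-\theta}$. This gives

$$
\Lambda_ng\ge(c\eta^{-\theta}G-CG-C_\eta G_0)\rho^{-\theta}\mu.
$$

The two inequalities are incompatible if $\eta$ is small and then $G^*$ is large. Finally, let $\epsilon\to0$ and $G\to G_k$. ∎

**Lemma 2.2.** *For $u_0\in\mathcal X$, there is a unique maximal solution on $[0,T)$ which is locally bounded in $\mathcal X$. If $T<\infty$, then $\|u(t)\|_\infty\to\infty$ as $t\to T$. If $u_0$ is nonnegative and radially nonincreasing, then so is $u(t)$.*

*Proof.* For compactly supported data, the usual energy method gives a smooth local solution (cf. [13, 14]). It continues as long as $\|\nabla^2\psi\|_\infty$ is bounded, and $\|\nabla^2\psi\|_\infty\le C\|u\|_\infty$ for radial functions.

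By (2.3), $\frac d{dt}\|u\|_\infty\le\|u\|_\infty^2$. While $u$ is bounded, comparison with $Ce^{Ct}\langle r\rangle^{-\theta}$ controls $\|u\|_{(0)}$. Lemma 2.1 with $L=1$ then controls all the other norms. Truncating a general datum and passing to the limit proves existence and the continuation criterion.

Uniqueness follows from (2.4) and (2.5), and positivity from (2.3). The function $g=\partial_1u$ is odd in $x_1$ and solves

$$\partial_tg+\Lambda_ng=wDg+(w+Dw+2u)g.$$

The maximum principle for odd functions preserves its sign on $\{x_1>0\}$. ∎

The next estimate will be used only for compactness.

**Lemma 2.3.** *Let $b$ be Lipschitz, and let $\phi$ be smooth in $B_2\subset\mathbb R^m$ with $\Lambda_m\phi+b\cdot\nabla\phi=g$ there. For some $\alpha>0$,*

$$
\|\phi\|_{C^\alpha(B_1)}\le C\Bigl(\|g\|_{L^\infty(B_2)}+\|\phi\|_{L^\infty(B_2)}+\int|\phi|\langle r\rangle^{-m-\theta}dx\Bigr),
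$$

*where $C$ depends on the Lipschitz norm of $b$ in $B_2$.*

*Proof.* Normalize the bracket to be $1$. If $\theta>1$, write $b\cdot\nabla\phi=\nabla\cdot(b\phi)-\phi\nabla\cdot b$. The Riesz potential of order $\theta$ maps compactly supported bounded functions, and their first derivatives, into $C^{\theta-1}$. Interior regularity of $\theta$-harmonic functions then gives the claim.

If $\theta<1$, the commutator of $\Lambda_m$ with a cut-off is bounded. We may therefore assume that $\phi$ and $b$ have compact support and that the equation holds everywhere. Put $\phi_h=e^{h^2\Delta}\phi$ for $0<h\le1$. Since $b$ is Lipschitz,

$$|\nabla(\Lambda_m\phi_h+b\cdot\nabla\phi_h)|\le C/h.$$

Let $G=\sup|\nabla\phi_h|$. At a point where it is attained by $\pm\partial_j\phi_h$, the splitting used in Lemma 2.1 gives $\pm\Lambda_m\partial_j\phi_h\ge cG^{1+\theta}$. Thus $cG^{1+\theta}\le CG+C/h$, and so $G\le Ch^{-1/(1+\theta)}$. This is the $C^{\theta/(1+\theta)}$ bound. ∎

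**Lemma 2.4.** *Let $\sigma\in(0,p)\setminus\{s\}$. Suppose that $r^\sigma\phi$, $r^\sigma h_0$ and $r^\sigma h_1$ are bounded, and that $r^\theta\mathcal L_*\phi=h_0+Dh_1$ in distributions on $\{r>0\}$.*

1. *If $h_0=h_1=0$, then $\phi=0$.*
2. *If $r^{\sigma'}h_0$ and $r^{\sigma'}h_1$ are also bounded for some $\sigma'\in(\sigma,p)\setminus\{s\}$, then $\phi=cr^{-s}+O(r^{-\sigma'})$. Here $c=0$ unless $\sigma<s<\sigma'$.*

*Proof.* In the variable $\log r$, the operator $r^\theta\mathcal L_*$ acts on $r^\sigma\phi$ as a Fourier multiplier. By (2.6), the multiplier is the restriction of $P$ to the line $\operatorname{Re}z=\sigma$, where $P$ does not vanish.

By Stirling's formula, $\ell_m$ is an elliptic symbol of order $\theta\ne1$ on that line. Hence $1/P(z)$ and $z/P(z)$ are each the sum of a constant and a symbol of negative order. They are therefore Fourier transforms of finite measures, and $\phi$ is the sum of the corresponding convolutions with $h_0$ and $h_1$. This proves the first assertion.

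Moving the line to $\operatorname{Re}z=\sigma'$ changes each convolution kernel only by the residue at $z=s$, if that pole is crossed. The residue is a multiple of $r^{-s}$, which proves the second assertion. ∎

## 3. Proof of main results

### 3.1. Proof of Theorem 1.1

We prove a more precise statement.

**Proposition 3.1.** *There is $\Phi$ with $\mathcal N(\Phi)=0$ and $\Phi(0)=1$, such that $U=u_\Phi\in\mathcal X$ is positive and nonincreasing. For some $a>0$ and every $j\ge0$,*

$$
D^j(\Phi-F_*+ar^{-s})=O(r^{-s-\delta})\qquad(r\to\infty). \tag{3.1}
$$

*Moreover, $Z=(1+\theta^{-1}D)\Phi$ is positive and solves $\mathcal L_\Phi Z=0$.*

*Proof. Step 1: barriers.* For $0<\sigma<n$, the identity

$$
(d+D)\langle r\rangle^{-\sigma}=(d-\sigma)\langle r\rangle^{-\sigma}+\sigma\langle r\rangle^{-\sigma-2} \tag{3.2}
$$

shows that $u_{\langle r\rangle^{-\sigma}}$ is a positive combination of $\langle r\rangle^{-\sigma}$ and more negative powers of $\langle r\rangle$. Hence, for small $a>0$,

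$$
F_0=k_*\langle r\rangle^{-\theta}-a\langle r\rangle^{-s}
$$

has a positive nonincreasing density $u_{F_0}$.

Put $G^\pm=F_*-ar^{-s}\pm Kr^{-s-2\delta}$. By (2.4) and (2.6),

$$
\mathcal N(G^\pm)=\pm KP(s+2\delta)r^{-s-2\delta-\theta}+\mathcal B(G^\pm-F_*,G^\pm-F_*).
$$

For $G^-$, the last term is nonnegative. Indeed, it is a square if $n=2$, and $s+2\delta<1$ if $n=1$. Thus $\mathcal N(G^-)\ge0$ for $r>0$.

Write $G^+=F_*-r^{-\theta}e(r)$. The function $e$ increases up to a point $r_1$ and decreases afterwards. We have $Kr_1^{-2\delta}<a$, and $r_1\to\infty$ and $e(r_1)\to0$ as $K\to\infty$. For $r\ge r_1$, the quadratic term is $O(r^{-2s})$ uniformly in $K$. Therefore $\mathcal N(G^+)\le0$ on $r\ge r_1$ when $K$ is large.

Let $\bar e(r)=e(\max\{r,r_1\})$. Then $F_*-r^{-\theta}\bar e$ is the minimum of the rescaled functions $F_*-r^{-\theta}e(r/\lambda)$ over $0<\lambda\le1$. The minimum is attained with $r/\lambda\ge r_1$.

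Since $\mathcal N(F_*)=0$, we can choose $\sigma<\theta$ so close to $\theta$ that, for every $K'>0$,

$$\mathcal N(K'r^{-\sigma})\le0\quad\text{wherever}\quad K'r^{-\sigma}\le(k_*-e(r_1))r^{-\theta}.$$

Define

$$
\bar F=\min\{F_*-r^{-\theta}\bar e,\ K'r^{-\sigma}\}.
$$

For large $K'$, the second function is the smaller one only at points $r\le r_1$. Consequently, at each $r>0$, the function $\bar F$ is touched from above by a function $G\ge\bar F$ which satisfies $\mathcal N(G)\le0$ at that point.

The function $r^\theta(F_*-F_0)$ is positive and continuous on $[0,\infty)$, and it equals $ar^{\theta-s}+O(r^{\theta-s-2\delta})$ at infinity. Choosing $K$ and then $K'$ large, we obtain $G^-\le F_0\le\bar F$.

*Step 2: an invariant set.* The inequalities $G^-\le F\le\bar F$ are preserved by the flow. Indeed, a positive maximum of $F-\bar F$ or of $G^--F$ is attained at a finite point away from the origin, where the potential in (2.4) is bounded. We then apply (2.5) and Gronwall's inequality.

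If $u$ is nonnegative and nonincreasing, then $u\le8F\le C\min\{r^{-\sigma},r^{-\theta}\}$. If $u(t,0)$ is large, it follows that $u\le u(t,0)/2$ for $r\ge Cu(t,0)^{-1/\sigma}$. Hence

$$
\partial_tu(t,0)=u(t,0)^2-\Lambda_nu(t,0)\le u(t,0)^2-c\,u(t,0)^{1+\theta/\sigma}<0.
$$

So the bound $u(t,0)\le A$ is preserved for large $A$, and it implies $u\le G_0\langle r\rangle^{-\theta}$.

Choose $G_1,G_2,\dots$ successively by Lemma 2.1 with $L=1$, large enough that $u_{F_0}$ satisfies the bounds. Let $\mathcal C$ be the set of nonnegative nonincreasing $u\in\mathcal X$ such that

$$
G^-\le F\le\bar F,\qquad u(0)\le A,\qquad |\nabla^ku|\le G_k\langle r\rangle^{-\theta-k}\quad(k\ge1).
$$

This set is nonempty, convex and compact in $C^\infty(\mathbb R^n)$. It is invariant under the flow, which is global on it. By compactness and uniqueness, the flow is jointly continuous on $[0,\infty)\times\mathcal C$.

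The Schauder–Tychonoff theorem gives a fixed point of the time-$2^{-j}$ map for each $j$. Any limit of these points is stationary, and we call the corresponding function $\Phi$. The barriers give $\Phi=F_*-ar^{-s}+O(r^{-s-2\delta})$. Interpolation with the bounds $|D^k\Phi|\le C_kr^{-\theta}$ yields (3.1). In particular $U\sim u_*$ at infinity, so $U>0$.

*Step 3: positivity of $Z$.* Put $\Phi_L=L^{-\theta}\Phi(r/L)$. The barriers imply

$$
c\,r^{-\theta}\min\{1,r^{\theta-s}\}\le F_*-\Phi\le Cr^{-s}. \tag{3.3}
$$

For small $L$, this gives $\Phi_L\ge\Phi$ on $r\ge C'L$. On $r\le C'L$, we have $\Phi_L\ge L^{-\theta}\Phi(C')\ge\Phi(0)$.

Let $L_1\le1$ be maximal such that $\Phi_L\ge\Phi$ for all $L\le L_1$. If $L_1<1$, then (2.4) and (2.5) imply $\Phi_{L_1}>\Phi$ everywhere. Since

$$\Phi_L-\Phi=a(1-L^{s-\theta})r^{-s}+O(r^{-s-\delta})$$

uniformly for $L$ near $L_1$, the inequality persists beyond $L_1$. This is a contradiction.

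Thus $Z=-\theta^{-1}\partial_L\Phi_L|_{L=1}\ge0$. Differentiating $\mathcal N(\Phi_L)=0$ gives $\mathcal L_\Phi Z=0$, and (2.5) gives $Z>0$. A final rescaling makes $\Phi(0)=1$. ∎

Theorem 1.1 follows. We record some consequences, with $z_0=a(s-\theta)/\theta$:

$$
Z\asymp\langle r\rangle^{-s},\qquad Z=z_0r^{-s}+O(r^{-s-\delta}),\qquad |(s+D)Z|\le C\langle r\rangle^{-s-\delta}, \tag{3.4}
$$

$$
\mathcal L_\Phi\Phi=\mathcal B(\Phi,\Phi)\asymp\langle r\rangle^{-2\theta},\qquad \mathcal L_\Phi\langle r\rangle^{-\sigma}=(P(\sigma)+o(1))r^{-\sigma-\theta}\quad(r\to\infty,\ 0<\sigma<p). \tag{3.5}
$$

### 3.2. The linearized operator

**Proposition 3.2.** *Let $0<\sigma<s$. If $\phi$ is smooth and radial, $\phi(0)=0$ and $\rho^\sigma\phi$ is bounded, then*

$$
\sup\rho^\sigma|\phi|\le C\sup\rho^{\sigma+\theta}|\mathcal L_{\Phi_L}\phi|,
$$

*with $C$ independent of $L$.*

*Proof.* By scaling, we may take $L=1$. Suppose that $\phi_k(0)=0$, $\sup\langle r\rangle^\sigma|\phi_k|=1$ and $\sup\langle r\rangle^{\sigma+\theta}|\mathcal L_\Phi\phi_k|\to0$. Choose $r_k$ with $\langle r_k\rangle^\sigma|\phi_k(r_k)|\ge1/2$.

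If $r_k\to\infty$, then Lemma 2.3 shows that a subsequence of $r_k^\sigma\phi_k(r_kx)$ converges locally uniformly away from the origin. By (3.1), the limit is a nonzero solution of $\mathcal L_*\phi=0$ with $|\phi|\le r^{-\sigma}$. This contradicts Lemma 2.4.

Otherwise, a subsequence converges locally uniformly to some $\phi\not\equiv0$ with $\phi(0)=0$ and $|\phi|\le\langle r\rangle^{-\sigma}$. The limit solves $\mathcal L_\Phi\phi=0$, both in distributions and in the viscosity sense. We write this as

$$
r^\theta\mathcal L_*\phi=e_0\phi+D(e_1\phi),\qquad e_1=r^\theta(w_{F_*}-w_\Phi),\quad e_0=r^\theta(V_{F_*}-V_\Phi)-De_1.
$$

By (3.1), $|e_0|+|e_1|\le C\langle r\rangle^{\theta-s}$. Each application of Lemma 2.4 therefore improves the decay exponent of $\phi$ by any amount less than $s-\theta$, until $s$ is crossed. After finitely many steps, $\phi=cr^{-s}+o(r^{-s})$.

Hence $\tilde\phi=\phi-(c/z_0)Z$ is a solution which is $o(Z)$ at infinity. If $\tilde\phi\not\equiv0$, then $\tilde\phi/Z$ attains a nonzero extremum. A multiple of the smooth solution $Z$ then touches $\tilde\phi$ without coinciding with it, contrary to (2.5).

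Thus $\phi$ is a multiple of $Z$. Since $\phi(0)=0$ and $Z(0)=1$, we get $\phi=0$, a contradiction. ∎

We also need a strict subsolution and a strict supersolution, with decay slightly different from that of $Z$.

**Lemma 3.3.** *Let $\sigma_\pm=s\mp\delta$. There are continuous radial functions $\Psi^\pm\asymp\langle r\rangle^{-\sigma_\pm}$ with the following property. For each $x_0$, there is a smooth radial $\varphi$ such that $\pm\varphi\le\pm\Psi^\pm$ everywhere and, at $x_0$,*

$$
\varphi=\Psi^\pm,\qquad \pm\mathcal L_\Phi\varphi\ge c\langle r\rangle^{-\sigma_\pm-\theta},\qquad |(\sigma_\pm+D)\varphi|\le C\langle r\rangle^{-\sigma_\pm-\delta}.
$$

*The constants do not depend on $x_0$.*

*Proof.* By (3.5), there is $R$ such that $\pm\mathcal L_\Phi\langle r\rangle^{-\sigma_\pm}\ge c\langle r\rangle^{-\sigma_\pm-\theta}$ for $r\ge R$. Choose $A$ so large that

$$
\langle r\rangle^{-\sigma_+}<AZ\quad\text{and}\quad Z<A\langle r\rangle^{-\sigma_-}\qquad(r\le R).
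$$

Then choose $R'$ so that $2AZ<\langle r\rangle^{-\sigma_+}$ and $2A\langle r\rangle^{-\sigma_-}<Z$ for $r\ge R'$.

If $\chi$ is a radial cut-off equal to $1$ on a sufficiently large ball, then (3.5) gives $\mathcal L_\Phi(\chi\Phi)\ge c>0$ on $r\le R'$. Take $\epsilon>0$ with $2\epsilon\chi\Phi<\min\{Z,\langle r\rangle^{-\sigma_+}\}$, and set

$$
\Psi^+=\max\{\langle r\rangle^{-\sigma_+}-AZ,\ \epsilon\chi\Phi\},\qquad \Psi^-=\min\{A\langle r\rangle^{-\sigma_-},\ Z-\epsilon\chi\Phi\}.
$$

In both cases, the first entry can be selected only for $r>R$, and the second only for $r<R'$. We take $\varphi$ to be the entry selected at $x_0$. ∎

In what follows, we write

$$Z_L=L^{-s}Z(r/L),\qquad \Psi^\pm_L=L^{-\sigma_\pm}\Psi^\pm(r/L).$$

When we apply a differential operator to $\Psi_L^\pm$ at a point, we mean the rescaled function $\varphi$ of Lemma 3.3. This is legitimate at touching points, because $\Psi^+$ and $\Psi^-$ will enter the barriers with the appropriate signs.

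### 3.3. Proof of Theorems 1.2 and 1.3

We first give an explicit criterion for type II blow-up.

**Proposition 3.4.** *For every $A_0>1$, there is $L_*>0$ with the following property. Let $u_0\in\mathcal X$, and let $F_0(0)=L_0^{-\theta}$ with $0<L_0<L_*$. Put $\rho_0=(r^2+L_0^2)^{1/2}$ and assume*

$$
\begin{gathered}
\max_{k\le6}\ \sup\rho_0^{\theta+k}|\nabla^ku_0|<A_0,\qquad \sup\rho_0^{s-\theta}|F_0-\Phi_{L_0}|<A_0,\\
\sup\rho_0^s|\mathcal N(F_0)|<A_0,\qquad \min_{r\le1/A_0}\rho_0^s\,\mathcal N(F_0)>1/A_0.
\end{gathered} \tag{3.6}
$$

*Then the solution blows up at a finite time $T$, and (1.5) and (1.6) hold.*

*Proof.* Define

$$
L(t)=F(t,0)^{-1/\theta},\qquad \phi=F-\Phi_{L(t)},\qquad y=\partial_tF,\qquad \alpha(t)=L^sy(t,0).
$$

With $\mathcal P=\partial_t-\mathcal L_F$, we have

$$
\mathcal Py=0,\qquad \mathcal L_{\Phi_L}\phi=y-\mathcal B(\phi,\phi),\qquad \phi(t,0)=0,\qquad \frac d{dt}L^{s-\theta}=-\frac{s-\theta}\theta\,\alpha. \tag{3.7}
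$$

Let $[0,T_1)$ be the maximal subinterval of $[0,\min\{T,\tau\})$ on which

$$
|u|\le A_1\rho^{-\theta},\qquad |y|\le A_2\rho^{-s},\qquad |\phi|\le A_3\rho^{\theta-s},\qquad \alpha>0. \tag{3.8}
$$

The weighted suprema in (3.8) are continuous in time by Lemma 2.2 and (2.2). The constants are chosen in the order

$$A_1,\quad A_2,\quad A_3,\quad \rho_1,\quad M,\quad \tau,\quad L_*.$$

The numbers $A_1,A_2,A_3>A_0$ and $M$ are large, and $\rho_1$, $\tau$ and $L_*$ are small. We shall improve each inequality in (3.8).

*Step 1: derivative bounds and the bound on $u$.* By (3.7) and (3.8), $L$ decreases and

$$
|\dot L|/L\le CA_2L^{\theta-s}=CA_2L^{\kappa-\theta}\le L^{-\theta}. \tag{3.9}
$$

Lemma 2.1 and (2.2) give

$$
|D^k\phi|\le C_1\rho^{-\theta}\quad(k\le6),\qquad |y|+|\partial_tu|\le C_1\rho^{-2\theta}, \tag{3.10}
$$

where $C_1$ depends only on $A_0$ and $A_1$. Since $\rho^\theta|\phi|\le A_3\rho^\kappa$, interpolation yields

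$$
|D^j\phi|\le C\rho^{-\theta}\min\{1,\rho^{2\kappa/3}\}\qquad(j\le2). \tag{3.11}
$$

The same bound holds for $u_\phi$, $w_\phi$ and $V_\phi$. Thus $|u|\le(\|U\|_{(0)}+1)\rho^{-\theta}$ for $\rho\le\rho_1$.

For $\rho\ge\rho_1$, integration of (3.10) in time gives $|u|\le(A_0+1)\rho^{-\theta}$. Taking $A_1=2(A_0+\|U\|_{(0)}+1)$ improves the first bound in (3.8).

*Step 2: trapping of the time derivative.* Put $\epsilon_0=\delta/\theta$ and $\beta=\epsilon_0\delta/2$. Consider

$$
y^\pm=\alpha_\pm(t)Z_L\mp\Psi_L^+\pm(K+Mt),\qquad \alpha_\pm(t)=\alpha_\pm^0\pm(L_0^\beta-L^\beta).
$$

By (3.4) and (3.6), we can choose $\alpha_+^0$ large, $\alpha_-^0>0$ small and $K$ large, all depending only on $A_0$, so that $y^-<y<y^+$ at $t=0$. We require $M\tau\le1$.

Lemma 3.3, (3.4) and (3.11) give

$$
\pm\mathcal Py^\pm\ \ge\ c\rho^{\delta-s-\theta}+M+c\beta L^\beta\frac{|\dot L|}L\rho^{-s}-E_1-E_2.
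$$

The error

$$
E_1=C\rho^{-\theta}\min\{1,\rho^{2\delta}\}(\rho^{-s}+\rho^{\delta-s})+C\rho^{-\theta}
$$

comes from $\mathcal L_F-\mathcal L_{\Phi_L}$ and from the spatially constant term. The error

$$
E_2=C\frac{|\dot L|}L\bigl((L/\rho)^\delta+L^\delta\bigr)\rho^{-s}
$$

comes from the time dependence of $Z_L$ and $\Psi_L^+$.

For $\rho\le\rho_1$, we have $E_1\le\frac c3\rho^{\delta-s-\theta}$. For $\rho\ge\rho_1$, we have $E_1\le M$.

If $\rho\ge L^{1-\epsilon_0}$, then $E_2\le CL^{2\beta}(|\dot L|/L)\rho^{-s}$, which is absorbed by the third positive term. If $\rho\le L^{1-\epsilon_0}$, then (3.9) gives

$$
E_2\le CL^{\theta-s}\rho^{-s}\le\tfrac c3\rho^{\delta-s-\theta},
$$

because $(1-\epsilon_0)(\theta-\delta)\ge\theta-2\delta>s-\theta$. This is where the inequality $s<2\theta$ is decisive.

We conclude that $\pm\mathcal Py^\pm>0$. At infinity, $y\to0$ and $y^\pm\to\pm(K+Mt)$. A first contact would therefore occur at a finite point, where it would contradict (2.5). Hence $y^-<y<y^+$ on $[0,T_1)$. In particular,

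$$
\tfrac12\alpha_-^0\le\alpha(t)\le2\alpha_+^0, \tag{3.12}
$$

and $|y|\le C(A_0)\rho^{-s}$ for $\rho\le1$. For $\rho\ge1$, we use (3.10). This fixes $A_2$ in terms of $A_0$ and $C_1$, and improves the second and fourth inequalities in (3.8).

*Step 3: the bound on $\phi$.* For $\rho\le\rho_1$, (3.11) gives

$$
|\mathcal B(\phi,\phi)|\le C\rho^{\kappa/3}\rho^{-s}\le\rho^{-s}.
$$

For $r\ge\rho_1/4$, we write

$$\phi=(F_0-\Phi_{L_0})+\int_0^ty\,dt'+(\Phi_{L_0}-\Phi_L).$$

By (3.3), (3.6) and (3.8),

$$
|\phi|\le A_0\rho^{\theta-s}+(\tau A_2+CL_0^{s-\theta})r^{-s}\le(A_0+1)\rho^{\theta-s}.
$$

Interpolating this with (3.10), we find $|\mathcal B(\phi,\phi)|\le C(A_0,C_1)\rho^{-s}$ for $\rho\ge\rho_1$. This constant does not depend on $A_3$.

Proposition 3.2 with $\sigma=s-\theta$, applied to (3.7), now gives

$$|\phi|\le C(A_0,C_1,A_2)\rho^{\theta-s}.$$

Taking $A_3$ larger than twice this constant improves the remaining inequality.

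It follows that $T_1=\min\{T,\tau\}$. By (3.7) and (3.12), $T_1\le CL_0^{s-\theta}<\tau$. Thus $T=T_1$ is finite. Lemma 2.2 forces $L(t)\to0$, and

$$
L(t)^{s-\theta}\asymp T-t. \tag{3.13}
$$

From here on, constants may depend on the solution. Lemma 2.1 bounds derivatives of every order, so interpolation with (3.8) proves (1.6). For every $\epsilon>0$, it also gives

$$
|\mathcal B(y,y)|\le C\rho^{-2s-\epsilon},\qquad |\mathcal B(\phi,y)|\le C\rho^{\theta-2s-\epsilon}\qquad(\rho\le1). \tag{3.14}
$$

*Step 4: convergence of $\alpha(t)$.* Take $\epsilon=\beta$ and $\nu=s-\theta-\delta+\beta>0$. The function $z=\partial_ty$ satisfies $|z|\le C\rho^{-3\theta}$ by (2.2). For $\rho\le1$, (3.14) gives

$$
|\mathcal Pz|=2|\mathcal B(y,y)|\le CL^{-\nu}\rho^{-s-\delta-\theta}.
$$

Lemma 3.3 and (3.11) imply

$$
\mathcal P(L^{-\nu}\Psi_L^-)\ge L^{-\nu}\rho^{-s-\delta}\Bigl[(c-C\rho^{2\delta})\rho^{-\theta}+\frac{|\dot L|}L\bigl(c\nu-C(L/\rho)^\delta\bigr)\Bigr].
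$$

The last parenthesis is negative only if $\rho\le CL$. There $|\dot L|/L\le CL^\kappa\rho^{-\theta}$ by (3.9). So the square bracket is at least $\frac c2\rho^{-\theta}$ when $\rho\le\rho_2$ and $t\ge t_2$, for some small $\rho_2$ and some $t_2<T$.

If $\rho\ge\rho_2$ or $t\le t_2$, a large multiple of $L^{-\nu}\Psi_L^-$ dominates $|z|$, because $3\theta>s+\delta$. Comparison therefore gives

$$
|z|\le CL^{-\nu}\rho^{-s-\delta}. \tag{3.15}
$$

Next, $y-\alpha Z_L$ vanishes at the origin, and

$$
\mathcal L_{\Phi_L}(y-\alpha Z_L)=z-2\mathcal B(\phi,y).
$$

The right-hand side is bounded by $CL^{-\nu}\rho^{-s-\delta}$. This follows from (3.14) and (3.15) for $\rho\le1$, and from the bound $C\rho^{-3\theta}$ for $\rho\ge1$. Proposition 3.2 with $\sigma=s+\delta-\theta$ yields

$$
|y-\alpha Z_L|\le CL^{-\nu}\rho^{\theta-s-\delta}. \tag{3.16}
$$

Fix $t$, and put $L=L(t)$ and $r=L^{1-\epsilon_0}$. For $t\le t'\le(t+T)/2$, we have $L(t')\asymp L$ by (3.13). Then (3.4) and (3.16) give

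$$
|r^sy(t',r)-z_0\alpha(t')|\le C\bigl(L^{2\beta}+L^{\kappa-\delta-\beta}\bigr)\le CL^\beta.
$$

On the other hand, (3.13) and (3.15) give

$$
r^s|y(t',r)-y(t,r)|\le C(T-t)L^{-\nu}r^{-\delta}\le CL^\beta.
$$

Thus $|\alpha(t')-\alpha(t)|\le CL(t)^\beta$. Summing over dyadic time intervals, we obtain $\alpha(t)=\alpha_\infty+O(L^\beta)$, where $\alpha_\infty>0$ by (3.12). Integration of the last equation in (3.7) proves (1.5). ∎

*Completion of the proof of Theorems 1.2 and 1.3.* Conditions (3.6) are open with respect to $\|\cdot\|_{(6)}$. It remains to exhibit data which satisfy them with a fixed $A_0$ and arbitrarily small $L_0$.

By (3.5), and since $P(s-\theta)>0$ and $s<2\theta$, the function $\Xi=\langle r\rangle^{\theta-s}+A\Phi$ satisfies

$$\mathcal L_\Phi\Xi\asymp\langle r\rangle^{-s}$$

when $A$ is large. For small $l>0$, put

$$
F^1=\Phi_l+l^{\theta-s}\Xi(r/l),\qquad \rho_l=(r^2+l^2)^{1/2}.
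$$

Since $0<s-\theta<n$, (3.2) shows that $u_{F^1}>0$. By (2.4),

$$
c\rho_l^{-s}-C\rho_l^{\kappa-s}\le\mathcal N(F^1)\le C\rho_l^{-s}+C\rho_l^{\kappa-s}. \tag{3.17}
$$

Let $\chi$ be a nonnegative radial cut-off, equal to $1$ for $r\le1$ and to $0$ for $r\ge2$. Define the datum either by $u_0=\chi u_{F^1}$ or by $F_0=\chi F^1$. In both cases, $F_0=F^1$ for $r\le1$ and $|\nabla^ku_0|\le C_k\rho_l^{-\theta-k}$.

Evaluation at the origin gives $L_0=l(1+O(l^\kappa))$. Hence

$$|\Phi_{L_0}-\Phi_l|\le Cl^\theta\rho_l^{-s}\le C\rho_l^{\theta-s},$$

and the first two conditions of (3.6) follow.

For $r\le1/2$, we have $\mathcal N(F_0)=\mathcal N(F^1)+O(1)$. For $r\ge1/2$, (2.2) gives $|\mathcal N(F_0)|\le Cr^{-2\theta}$. Together with (3.17), this proves the last two conditions, with $A_0$ independent of $l$.

The first choice of datum is nonnegative and compactly supported. When $n=1$, the second choice gives an odd function $\omega_0=-xF_0\in C_c^\infty$.

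Let $\mathcal O$ consist of all data satisfying the hypotheses of Proposition 3.4, together with their rescalings $\mu^\theta u_0(\mu x)$. This set is open. Rescaling multiplies the mass by $\mu^{\theta-n}$, so every positive mass occurs.

By (3.10), $u(T,x)$ exists for $x\ne0$. Since $\theta-s-\varepsilon>-\theta$, the limits (1.7) follow from (1.5), (1.6) and Theorem 1.1.

Finally, let $n=1$ and $u_0\in L^1$. Then $\omega$ is bounded, and $|\partial_x\omega|=|u|\le C|x|^{-\theta}$ gives the uniform $C^{1-\theta}$ bound. Integrating the expansion of $u(T,x)$ from the origin gives that of $\omega(T,x)$. ∎

### 3.4. Properties of the exponent

It remains to verify the facts about $s$ used above. The proof is independent of the preceding subsections.

**Proposition 3.5.** *Let $n\in\{1,2\}$ and $0<\theta<n$. The equation $q(\sigma)=2q(\theta)$ has exactly one root $s$ in the strip $0<\operatorname{Re}\sigma<p$. This root is real and simple, and $s>\theta$. The function $q$ is increasing on $(0,p)$. Moreover:*

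1. *If $n=1$, then $s<1$. In particular, $s<2\theta$ for $\theta\ge1/2$.*
2. *If $n=2$, then $s<2\theta$ if and only if $\theta>1$.*

*Proof.* By the product formula for $\Gamma$, the function $q$ is a limit of positive multiples of finite products of factors $(\sigma-b)/(\sigma-a)$. The intervals $[a,b]$ which occur, with $j\ge0$, are:

- $[-\theta-2j,-2j]$, for both values of $n$;
- $[4+2j,\,6-\theta+2j]$, for $n=2$;
- $[2-\theta,\,3-\theta]$ and $[3+2j,\,5-\theta+2j]$, for $n=1$.

For each $n$, these intervals are pairwise disjoint and do not meet $(0,p)$.

If $\operatorname{Im}\sigma>0$, the argument of a factor is the angle under which $[a,b]$ is seen from $\sigma$. Therefore $0<\arg q(\sigma)<\pi$, and there are no nonreal roots. On $(0,p)$, every factor has a positive logarithmic derivative. Since $q(0)=0$ and $q(\sigma)\to\infty$ as $\sigma\uparrow p$, the general assertions follow.

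Let $n=1$. The inequality $s<1$ is equivalent to $\ell_3(1)>\ell_3(\theta)$. The function $x\mapsto(\log\Gamma)'(x+\theta/2)-(\log\Gamma)'(x)$ is decreasing, so $\ell_3$ increases on $(0,(3-\theta)/2)$. This interval contains both $\theta$ and $1$, which proves the first statement.

Let $n=2$, and define for $x>0$

$$
g(x)=\frac{\Gamma(3x)\Gamma(x)}{\Gamma(2x)^2}=\prod_{j\ge0}\Bigl(1-\frac{x^2}{(j+2x)^2}\Bigr)^{-1}.
$$

The product shows that $g$ is strictly increasing. From

$$
q(\sigma)=2^{\theta-1}\frac{\Gamma(\frac{\sigma+\theta}2)\Gamma(2-\frac\sigma2)}{\Gamma(\frac\sigma2)\Gamma(3-\frac{\sigma+\theta}2)}
$$

we obtain

$$
\frac{q(2\theta)}{2q(\theta)}=\frac{g(\theta/2)}{g(1-\theta/2)}.
$$

The right-hand side exceeds $1$ exactly when $\theta>1$. Since $q$ is increasing on $(0,4)$, the second statement follows. ∎
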